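\documentclass[smallcondensed,final]{svjour3}
\smartqed
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lor}{\mathbb{L}}
\newcommand{\Sp}{\mathbb{S}^2_+}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\epi}{epi}
\DeclareMathOperator{\xc}{xc}

\begin{document}

\title{On the exponential gap between parametric linear and second-order conic optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
In this paper, we ask whether second-order cones can shorten the exact description of a polyhedral object. We construct a parametric second-order conic optimization problem with $O(\log N)$ linear inequalities and a single three-dimensional cone whose optimal value function is piecewise linear with $N$ pieces. We prove that every parametric linear optimization problem with this value function has $\Omega(\sqrt N/\log N)$ variables, even if arbitrary real data are allowed. Thus a second-order cone lift of a polygon can be exponentially smaller than all of its linear lifts. Multiplying the number of cones by a constant yields a further exponential gap. For the interpolation of a strongly convex algebraic function on a generic uniform mesh, the gap occurs if and only if the function is not rational. In the opposite direction, we show that a second-order cone lift of any polytope can be linearized exactly, with polynomial overhead, whenever the vertices have rational preimages of polynomial bit length.
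\end{abstract}

\section{Introduction}
We compare parametric second-order conic optimization (SOCO) problems with parametric linear optimization (LO) problems that have the same optimal value function. Let $\Lor^n_+:=\{x\in\R^n \mid x_1\ge\|x_{2:n}\|\}$, let $\mathcal L\subseteq\R^{\bar n}$ be a Cartesian product of such cones, and consider
\[
(\mathrm P_\epsilon)\qquad \psi(\epsilon):=\inf_x\big\{(c+\epsilon\bar c)^Tx \mid Ax=b,\ x\in\mathcal L\big\},\qquad \epsilon\in\R .
\]
This is a parametric LO problem when every factor of $\mathcal L$ is a half-line.

Mohammad-Nezhad and Terlaky~\cite{MT} split the domain of $\psi$ into finitely many invariancy intervals, nonlinearity intervals, and transition points. Nonlinearity intervals, on which $\psi$ can be curved, have no counterpart in LO. Is curvature all that the cones add? If $\psi$ is piecewise linear, then some LO problem has the same value function, and the question is how large that problem must be.

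The function $\psi$ is determined by the image of the feasible set under $x\mapsto(\bar c^Tx,c^Tx)$. The question is therefore an instance of a basic problem on extended formulations: \emph{can a polytope have a SOCO formulation that is much smaller than all of its LO formulations?}

\subsection{Related works}
The known evidence suggests a negative answer. Ben-Tal and Nemirovski~\cite{BTN} showed that $\Lor^3_+$ is approximated within relative error $\varepsilon$ by the projection of a polyhedron with $O(\log(1/\varepsilon))$ facets. Hence an argument that tolerates exponentially small errors cannot separate the two models. Counting breakpoints does not separate them either, since a parametric LO problem can already have exponentially many~\cite{Murty}.

The theory of linear lifts goes back to Yannakakis~\cite{Yan}, and it was extended to other cones by Gouveia, Parrilo and Thomas~\cite{GPT}. Exponential gaps between linear and semidefinite factorizations are known for general nonnegative matrices~\cite{FMPTW}, and Shitov~\cite{ShEDM} obtained a gap with $2\times2$ factors. Those matrices are not slack matrices of polytopes. A large gap for polytopes was asked for in~\cite{FGPRT}. The best published gap that we know is due to Fawzi, Saunderson and Parrilo~\cite{FSP}. They gave polytopes in $\R^{2d}$ with semidefinite lifts of size $O(d\log d)$ whose linear lifts have size $\Omega(d^2)$. We know of no superpolynomial gap for second-order cone lifts, which are far more restrictive than semidefinite ones~\cite{Fawzi}.

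In the plane, Scheiderer~\cite{Sch} proved that every closed convex semialgebraic set has a second-order cone lift. Fiorini, Rothvo\ss\ and Tiwary~\cite{FRT} proved that linear lifts of a generic $N$-gon have size $\Omega(\sqrt N)$, and Shitov~\cite{ShPoly} proved that $O(N^{2/3})$ always suffices. The argument in~\cite{FRT} counts algebraically independent coordinates. It applies to second-order cone lifts as well, so it cannot distinguish them from linear lifts.

\subsection{Contribution}
We answer the question affirmatively, with the smallest possible nonlinear ingredient and in the smallest possible dimension. Our main results are:
\begin{itemize}
\item An explicit $N$-gon has a lift with $4\log N+3$ linear inequalities and \emph{one} cone $\Lor^3_+$, while its linear lifts have size $\Omega(\sqrt N/\log N)$, see Theorem~\ref{thm:gap}.
\item For every $p$, there are polygons with a lift consisting of $p$ cones and $O(\log N)$ inequalities, for which every lift with a small constant fraction of these cones has size $\Omega(\sqrt N/\log N)$, see Theorem~\ref{thm:cones}.
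\item The interpolant of a strongly convex algebraic function on a uniform mesh always has a second-order cone lift of size $O(\log N)$. On a generic mesh, it has a linear lift of this size if and only if the function is rational, see Theorem~\ref{thm:mesh}.
\item For polytopes of any dimension, the approximation theorem of~\cite{BTN} has an \emph{exact} counterpart when the vertices have rational preimages, see Theorem~\ref{thm:rational}.
\end{itemize}
The vertices of our polygons have irrational preimages, involving only square roots of integers in Theorem~\ref{thm:gap}. By Theorem~\ref{thm:rational}, no example with short rational preimages exists.

The key construction, Lemma~\ref{lem:sample}, stores exponentially many values of a convex function in the vertices of a polygon, and hides the curved boundary behind a second polygon. It uses reflections~\cite{BTN,KP} and the disjunctive formulation of Balas~\cite{Balas}. The lower bound adapts to lifts a dimension count of Shoup and Smolensky~\cite{SS} from algebraic complexity theory.

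\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the facts about lifts that we need. Section~\ref{sec:gap} proves the two gap theorems. Section~\ref{sec:mesh} treats interpolation, and Section~\ref{sec:rational} treats exact linearization. Section~\ref{sec:conclusion} discusses the limits of the results.

\paragraph{Notation}
Logarithms are to base $2$. The epigraph of a function $\Phi$ is $\epi\Phi$. We identify $\Sp$, the cone of $2\times2$ positive semidefinite matrices, with
$\{(a,b,c)\mid a,c\ge0,\ ac\ge b^2\}$. It is linearly isomorphic to $\Lor^3_+$ over $\Q$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lifts and optimal value functions}
\begin{definition}
An \emph{$(r,p)$-lift} of a convex set $C\subseteq\R^d$ consists of an affine map $\pi$ and a system whose solution set is mapped onto $C$ by $\pi$. The system may have any number of variables and linear equations. In addition it has $r$ linear inequalities and $p$ constraints that require an affine expression to lie in $\Lor^3_+$. All coefficients are arbitrary real numbers. The \emph{extension complexity} $\xc(P)$ of a polytope $P$ is the least $r$ such that $P$ has an $(r,0)$-lift.
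\end{definition}
Larger cones reduce to three-dimensional ones, since $x\in\Lor^n_+$ if and only if there are $t_2,\dots,t_n$ with
\begin{equation}\label{eq:split}
x_1\ge0,\qquad \sum_{l=2}^n t_l\le x_1,\qquad (x_1,x_l,t_l)\in\Sp,\quad l=2,\dots,n.
\end{equation}
If $C$ is bounded, then $\pi$ is constant along every direction that preserves the equations and leaves all slacks unchanged. Taking the slacks as variables, we obtain the standard form
\begin{equation}\label{eq:standard}
C=\pi\big(\{x\in\R^r_+\times(\Lor^3_+)^p \mid Ax=b\}\big),
\end{equation}
where $A$ has at most $r+3p$ rows.

Let $\Phi$ be a convex piecewise linear function on a compact interval, and let $P(\Phi)$ be the convex hull of its graph. We will use two simple observations.
\begin{itemize}
\item[(a)] If a convex set contains the vertices of $P(\Phi)$ and lies in $\epi\Phi$, then one additional inequality cuts $P(\Phi)$ out of it. This is the inequality given by the chord between the two ends of the graph.
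\item[(b)] Suppose that a parametric LO problem with $r$ nonnegative variables has the value function $\psi(\epsilon)=\min\{\eta+\epsilon\xi\mid(\xi,\eta)\in P(\Phi)\}$. Then $\xc(P(\Phi))\le r+2$. Indeed, the polyhedron $\{(\bar c^Tx,c^Tx+u)\mid x\text{ feasible},\ u\ge0\}$ is the epigraph of a closed convex function with the same conjugate as $\Phi$. It therefore equals $\epi\Phi$, and (a) applies.
\end{itemize}

\begin{lemma}[cf.~\cite{Balas}]\label{lem:union}
Let $C_1,\dots,C_q\subseteq\epi\Phi$ be convex sets whose union contains the vertices of $P(\Phi)$. If $C_i$ has an $(r_i,p_i)$-lift for each $i$, then $P(\Phi)$ has a $(q+1+\sum_i r_i,\ \sum_i p_i)$-lift.
\end{lemma}
\begin{proof}
We may assume that each $C_i$ is nonempty. Multiply the constant terms of the $i$th lift by a new variable $\mu_i\ge0$, impose $\sum_i\mu_i=1$, and add the $q$ image points. If $\mu_i>0$, then the $i$th point lies in $\mu_iC_i$. If $\mu_i=0$, then it is a recession direction of $C_i$, and so it lies in $\{0\}\times\R_+$. The resulting convex set contains every $C_i$ and lies in $\epi\Phi$. Now apply (a). \qed
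\end{proof}

\subsection{Reflections}
Let $\rho(z)=z-\omega(z)e$, where $e$ is a vector and $\omega$ is an affine function with $\omega(z+e)=\omega(z)+2$. Then $\rho$ is an involution that reverses the sign of $\omega$. The associated \emph{fold} maps $z$ to $z$ if $\omega(z)\le0$, and to $\rho(z)$ otherwise.

\begin{lemma}[cf.~\cite{KP}]\label{lem:fold}
For a convex set $C$, put $U(C):=\{z+\lambda e\mid z\in C,\ 0\le\lambda\le-\omega(z)\}$. Then $U(C)$ lies in $\conv(C\cup\rho(C))$, and it contains every point whose fold lies in $C$. A lift of $C$ yields a lift of $U(C)$ with two more inequalities.
\end{lemma}
\begin{proof}
The point $z+\lambda e$ lies between $z$ and $\rho(z)$. If $z'\in C$ is the fold of a point, then that point is $z'+\lambda e$ with $\lambda=0$ or $\lambda=-\omega(z')$. The last claim is clear from the definition. \qed
\end{proof}

Let $\Pi_k:=\conv\{(j,j^2)\mid j=0,\dots,2^k\}$. For $\omega(x,y)=2x-2^k$ and $e=(1,2^k)$, the reflection sends $(j,j^2)$ to $(2^k-j,(2^k-j)^2)$. Lemma~\ref{lem:fold} thus gives $\Pi_k=U(\Pi_{k-1})$. By induction,
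\begin{equation}\label{eq:parabola}
\Pi_k=\Big\{\Big(\sum_{i=0}^k\lambda_i,\ \sum_{i=0}^k2^i\lambda_i\Big)\ \Big|\ \lambda_i\ge0,\ \ \lambda_i+2\sum_{l<i}\lambda_l\le2^i,\ \ i=0,\dots,k\Big\}.
\end{equation}
In particular $\xc(\Pi_k)\le2k+2$. Such a logarithmic bound is well known, see~\cite{BFMP}.

\section{An exponential gap between LO and SOCO}\label{sec:gap}
Throughout this section, $k\ge1$, $n:=2^k$, and $N:=2n+2$.

\subsection{Sampling a convex function by a polygon}
Given $h:[0,n]\to\R$, let $P_h$ be the convex hull of the $N$ points
\begin{equation}\label{eq:points}
\big(j,\ j^2+h(j)\big),\qquad \big(j+\tfrac12,\ (j+\tfrac12)^2\big),\qquad j=0,\dots,n.
\end{equation}

\begin{lemma}\label{lem:sample}
Let $h:[0,n]\to[-\frac18,\frac18]$ be convex with Lipschitz constant at most $\frac14$. Let $H\subseteq\R^2$ be a convex set whose part over $[0,n]$ contains the graph of $h$ and lies in $\epi h$. Then all points~\eqref{eq:points} are vertices on the lower boundary of $P_h$. If $H$ has an $(r,p)$-lift, then $P_h$ has an $(r+4k+7,\ p)$-lift.
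\end{lemma}
\begin{proof}
Let $\Phi$ be the piecewise linear function on $[0,n+\frac12]$ through the points~\eqref{eq:points}. Its second differences at the interior nodes are $\frac12-2h(j)$ and $\frac12+h(j)+h(j+1)$, which are at least $\frac14$. Hence $\Phi$ is convex, every node is a vertex, and $P_h=P(\Phi)$.

Consider the convex sets
\begin{align*}
C_1&:=\{(x,y+y')\mid (x,y)\in\Pi_k,\ (x,y')\in H\},\\
C_2&:=\{(x+\tfrac12,\ y+x+\tfrac14)\mid(x,y)\in\Pi_k\}.
\end{align*}
The set $C_2$ is the convex hull of the second family of points in~\eqref{eq:points}, so $C_2\subseteq\epi\Phi$. The set $C_1$ contains the first family. It lies in $\epi(g+h)$, where $g$ is the piecewise linear interpolant of $x^2$ at the integers.

We claim that $g+h\ge\Phi$ on $[0,n]$. Write $x=j\pm u$ with $j\in\Z$ and $0\le u\le\frac12$. Then
\[
g(x)=x^2+u(1-u),\qquad \Phi(x)=x^2+u(\tfrac12-u)+(1-2u)h(j).
\]
Consequently,
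\[
g(x)+h(x)-\Phi(x)=\tfrac u2+\big(h(x)-h(j)\big)+2u\,h(j)\ \ge\ \tfrac u2-\tfrac u4-\tfrac u4=0 .
\]
Thus $C_1\subseteq\epi\Phi$. Lemma~\ref{lem:union} and~\eqref{eq:parabola} give a lift of $P_h$ with $3+(2k+2+r)+(2k+2)$ inequalities and $p$ cones. \qed
\end{proof}

The lower boundary of $C_1$ is curved between consecutive integers, but the vertices of $C_2$ cover every curved arc.

Our basic example is
\begin{equation}\label{eq:sqrt}
h(x)=-\frac{\sqrt{x+1}}{8n},\qquad H=\Big\{\Big(x,-\frac t{8n}\Big)\ \Big|\ t^2\le x+1\Big\}.
\end{equation}
The hypotheses of Lemma~\ref{lem:sample} hold because $n\ge2$, and $H$ has a $(0,1)$-lift. We denote the resulting polygon by $P_N$. Written out, the construction is the parametric SOCO problem
\begin{equation}\label{eq:example}
\begin{aligned}
\min\quad&\sum_{i=0}^k\big(2^i\lambda_i+(2^i+1)\lambda_i'\big)+\frac{1-\mu}4-\frac t{8n}
+\epsilon\Big(\sum_{i=0}^k(\lambda_i+\lambda_i')+\frac{1-\mu}2\Big)\\
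\text{s.t.}\quad&\lambda_i\ge0,\qquad \lambda_i+2\sum_{l<i}\lambda_l\le2^i\mu,\qquad\qquad i=0,\dots,k,\\
&\lambda_i'\ge0,\qquad \lambda_i'+2\sum_{l<i}\lambda_l'\le2^i(1-\mu),\qquad i=0,\dots,k,\\
&\Big(2\mu+\sum_{i=0}^k\lambda_i,\ \ \sum_{i=0}^k\lambda_i,\ \ 2t\Big)\in\Lor^3_+ .
\end{aligned}
\end{equation}
Here $0\le\mu\le1$ follows from the constraints with $i=0$. The chord inequality is omitted because it does not affect the minimum. The optimal value is $\psi_N(\epsilon)=\min\{\eta+\epsilon\xi\mid(\xi,\eta)\in P_N\}$, which has exactly $N$ linear pieces.

The feasible set of~\eqref{eq:example} is compact and has a strictly feasible point. Hence its standard form satisfies the primal and dual interior point conditions assumed in~\cite{MT}.

\subsection{On the algebraic degrees of the vertices}
The data of a lift are arbitrary real numbers, and a single real number can generate the field containing all vertices of $P_N$. The degree of that field is therefore no obstruction by itself. We also need that each vertex satisfies an equation of controlled degree in the data.

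We use the following case of quantifier elimination~\cite[Theorem~14.16]{BPR}. Suppose that a set is defined by sign conditions on integer polynomials of degree at most $2$, and that $m\ge1$ of its coordinates are projected away. Then the image is defined by a Boolean combination of sign conditions on integer polynomials of degree $2^{O(m)}$. This bound does not depend on the number of remaining coordinates. The case $p=0$ below, which suffices for Theorem~\ref{thm:gap}, does not need this result.

\begin{lemma}\label{lem:equation}
There is an absolute integer constant $K\ge1$ with the following property. Let a polygon $P$ have an $(r,p)$-lift, and put $s:=r+3p+2$ and $\delta:=2^{Kp}$. Then there is $\theta\in\R^{s^2}$ such that, for every point $(\xi,\eta)$ on the lower boundary of $P$ with $\xi\in\Q$, some $Q\in\Q[\Theta,Y]$ satisfies
\[
Q(\theta,\eta)=0,\qquad Q(\theta,Y)\not\equiv0,\qquad \deg_YQ\le\delta,\qquad\deg_\Theta Q\le\delta s .
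\]
\end{lemma}
\begin{proof}
Take the standard form~\eqref{eq:standard} with $\pi=(\pi_1,\pi_2)$. Let $\theta$ list the entries of $A$, $b$ and $\pi$, padded with zeros. There are at most $s(s-1)$ entries. The number $\eta$ is the attained minimum of $\pi_2(x)$ subject to
\[
Ax=b,\qquad \pi_1(x)=\xi,\qquad x\in\R_+^r\times(\Lor^3_+)^p .
\]
Write the equations as $\hat Ax=\hat b$. Choose a minimizer $x^*$ for which the set $J$ of its positive coordinates in the factor $\R^r_+$ is as small as possible.

The columns of $\hat A$ indexed by $J$ are linearly independent. Otherwise there is a nonzero $w$, supported on $J$, with $\hat Aw=0$. Small steps from $x^*$ along both $w$ and $-w$ are feasible, so the objective is constant along $w$. Moving in one of these directions until a coordinate vanishes contradicts the choice of $x^*$.

Fix the remaining coordinates of $\R^r_+$ at zero and drop the constraints $x_J\ge0$. The point $x^*$ is still a local minimizer, and hence a global one. Choose a nonsingular $|J|\times|J|$ submatrix in the columns $J$. Let $d>0$ be its determinant up to sign, with $d=1$ if $J=\emptyset$. Eliminating $x_J$ by Cramer's rule gives
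\begin{equation}\label{eq:reduced}
d\,\eta=\min\big\{\gamma_0+\gamma^Tz\mid Bz=\beta,\ z\in(\Lor^3_+)^p\big\}.
\end{equation}
Here $d$, $\gamma_0$, and the entries of $\gamma,B,\beta$ are polynomials in $\theta$ with rational coefficients and degree at most $r+1$. If $p=0$, then $Q=dY-\gamma_0$ has the required properties.

Let $p\ge1$. After deleting redundant rows or adding zero rows, $B$ has $3p$ rows. Apply quantifier elimination to the formula
\[
\exists\, z\in(\Lor^3_+)^p:\quad Bz=\beta,\quad \gamma_0+\gamma^Tz\le Y,
\]
with $(\gamma_0,\gamma,B,\beta,Y)$ as free variables. We obtain integer polynomials of total degree at most $2^{Kp}$. For the data of~\eqref{eq:reduced}, the formula holds exactly for $Y\in[d\eta,\infty)$. So one of these polynomials specializes to a nonzero polynomial in $Y$ that vanishes at $d\eta$. Substituting the expressions in $\theta$ for the data, and $dY$ for $Y$, yields $Q$. \qed
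\end{proof}

The following count is modelled on~\cite{SS}.

\begin{proposition}\label{prop:count}
In the setting of Lemma~\ref{lem:equation}, let $(\xi_i,\eta_i)$, $i=1,\dots,\kappa$, be points on the lower boundary of $P$ with $\xi_i\in\Q$. Suppose that each $\eta_i$ has degree at least $D$, possibly infinite, over $\Q(\eta_1,\dots,\eta_{i-1})$. Then
\begin{equation}\label{eq:count}
\kappa\log(D/\delta)\ \le\ s^2\log(1+\kappa D\delta s).
\end{equation}
\end{proposition}
\begin{proof}
By the hypothesis, the $D^\kappa$ products $\eta_1^{e_1}\cdots\eta_\kappa^{e_\kappa}$ with $0\le e_i<D$ are linearly independent over $\Q$.

Let $Q_i$ be the polynomial of Lemma~\ref{lem:equation} for $\eta_i$. Let $q_i(\theta)Y^{\delta_i}$ be the leading term of $Q_i(\theta,Y)$, so that $q_i(\theta)\ne0$ and $1\le\delta_i\le\delta$. The equation $Q_i(\theta,\eta_i)=0$ expresses $q_i(\theta)\eta_i^{\delta_i}$ through lower powers of $\eta_i$. By induction on $e$, we get
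\[
q_i(\theta)^e\eta_i^e=\sum_{l<\delta_i}a_{iel}(\theta)\,\eta_i^l,\qquad a_{iel}\in\Q[\Theta],\quad \deg a_{iel}\le e\delta s .
\]
Multiply all $D^\kappa$ products by the nonzero number $\prod_iq_i(\theta)^D$. They remain linearly independent. They now lie in the $\Q$-span of the numbers
\[
\theta^\alpha\,\eta_1^{l_1}\cdots\eta_\kappa^{l_\kappa},\qquad |\alpha|\le\kappa D\delta s,\quad 0\le l_i<\delta .
\]
There are at most $\delta^\kappa(1+\kappa D\delta s)^{s^2}$ such numbers. This quantity is therefore at least $D^\kappa$, which is~\eqref{eq:count}. \qed
\end{proof}

\subsection{The gap theorems}
We need two classical facts. By a theorem of Besicovitch~\cite{Bes}, the positive $D$th roots of $\kappa$ distinct primes generate a field of degree $D^\kappa$ over $\Q$. By Chebyshev's estimate, the number of primes up to $n+1$ is $\Omega(N/\log N)$.

\begin{theorem}\label{thm:gap}
The $N$-gon $P_N$ has a lift with at most $4\log N+3$ linear inequalities and one cone $\Lor^3_+$, whose coefficients are rational numbers with $O(\log N)$ bits. On the other hand,
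\[
\xc(P_N)=\Omega\big(\sqrt N/\log N\big).
\]
Moreover, every parametric LO problem with real data that has the same optimal value function as~\eqref{eq:example} has $\Omega(\sqrt N/\log N)$ variables.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:sample}, applied to~\eqref{eq:sqrt}, gives a $(4k+7,1)$-lift, and $4k+7\le4\log N+3$. Its coefficients are those of~\eqref{eq:example} and those of the chord between the rational points $(0,-\frac1{8n})$ and $(n+\frac12,(n+\frac12)^2)$.

For the lower bound, take the $\kappa=\Omega(N/\log N)$ vertices $(j,\ j^2-\sqrt{j+1}/(8n))$ for which $j+1$ is prime. By Besicovitch's theorem, they satisfy the hypothesis of Proposition~\ref{prop:count} with $D=2$. For an $(r,0)$-lift we have $\delta=1$ and $s=r+2$, so
\[
\kappa\le s^2\log(1+2\kappa s).
\]
We may assume that $s\le N$. Then the logarithm is $O(\log N)$, and hence $s^2=\Omega(N/\log^2N)$. The last claim follows from observation (b) of Section~\ref{sec:prelim}. \qed
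\end{proof}

\begin{remark}
A polytope with an $(r,p)$-lift has at most $2^{O(r+p)}$ vertices, see the concluding discussion in~\cite{FSED}. Hence it has a linear lift of size $2^{O(r+p)}$. Theorem~\ref{thm:gap} shows that this trivial linearization is optimal in the worst case, up to the constant in the exponent.
\end{remark}

The first cone is not the only one that matters.

\begin{theorem}\label{thm:cones}
There is an absolute constant $c_0>0$ such that, for all $p\ge1$ and $k\ge1$, some $N$-gon has a $(4k+7,p)$-lift, while each of its $(r,p')$-lifts with $p'\le c_0p$ satisfies
\[
r+p'\ge c_0\sqrt N/\log N .
\]
\end{theorem}
\begin{proof}
Put $D:=2^p$ and $h(x):=-(x+1)^{1/D}/(8n)$. Lemma~\ref{lem:sample} applies with
\[
H=\Big\{\Big(x,-\frac{t_p}{8n}\Big)\ \Big|\ t_1^2\le x+1,\ \ t_{l+1}^2\le t_l\ \text{ for } 1\le l<p\Big\},
\]
which has a $(0,p)$-lift. This gives the required lift of $P_h$.

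Now consider an $(r,p')$-lift of $P_h$ with $p'\le p/(2K)$, so that $\delta=2^{Kp'}\le\sqrt D$. As before, we may assume that $s=r+3p'+2\le N$. Apply Proposition~\ref{prop:count} to the vertices $(j,j^2+h(j))$ with $j+1$ prime. We obtain
\[
\kappa p/2\le s^2\log(1+\kappa D^2s)=O\big(s^2(p+\log N)\big).
\]
Dividing by $p$ gives $s^2=\Omega(\kappa/\log N)=\Omega(N/\log^2N)$. \qed
\end{proof}

\begin{remark}\label{rem:exp}
The proofs of Lemmas~\ref{lem:union} and~\ref{lem:sample} do not depend on which convex cones occur in the lift of $H$. For $h(x)=\frac18e^{-\sqrt{x+1}}$, we may take
\[
H=\{(x,y)\mid\exists\, t:\ t^2\le x+1,\ 8y\ge e^{-t}\}.
\]
Then $P_h$ has a lift with $O(\log N)$ inequalities, one second-order cone, and one exponential cone.

By the Lindemann--Weierstrass theorem, the numbers $e^{-\sqrt q}$, with $q$ prime, are algebraically independent. A semidefinite lift of order $m$ is specified by $O(m^4)$ real numbers. By quantifier elimination, the vertices are algebraic over the field that these numbers generate. Comparing transcendence degrees, as in~\cite{FRT,GRT}, gives $m=\Omega((N/\log N)^{1/4})$. Thus a single exponential cone gives an exponential saving over all semidefinite lifts of a polygon.
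\end{remark}

\section{Interpolation on a nonlinearity interval}\label{sec:mesh}
The gap is not peculiar to the polygons~\eqref{eq:points}. The value function $\psi$ of $(\mathrm P_\epsilon)$ is concave and semialgebraic. Away from finitely many points of its domain, it is therefore locally either affine or analytic with $\psi''<0$. On a compact interval of the second kind, it is natural to tabulate $\psi$ on a mesh and interpolate linearly. After rescaling the interval, the next theorem applies to $f=-\psi$.

Let $f$ be analytic and semialgebraic on an open interval containing $[0,1]$, with $f''>0$ on $[0,1]$. For any integer $N\ge3$ and any offset $\tau\in[0,1]$, define
\[
x_j:=\frac{j+\tau}N,\qquad \Gamma_{N,\tau}:=\conv\big\{(x_j,f(x_j))\mid j=0,\dots,N-1\big\}.
\]

\begin{theorem}\label{thm:mesh}
The following statements hold with constants that depend only on $f$.
\begin{itemize}
\item[(i)] The polygon $\Gamma_{N,\tau}$ has an $(O(\log N),O(1))$-lift.
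\item[(ii)] If $f$ is a rational function, then $\xc(\Gamma_{N,\tau})=O(\log N)$.
\item[(iii)] If $f$ is not a rational function, then $\xc(\Gamma_{N,\tau})=\Omega(\sqrt{N/\log N})$ for every $\tau$ outside a countable set.
\end{itemize}
\end{theorem}
\begin{proof}
(i) Let $0<m\le f''\le M$ on $[0,1]$, and put $F(x):=N^2f((x+\tau)/N)$ for $x\in[0,N-1]$. Then $m\le F''\le M$. Let $\Phi$ be the piecewise linear interpolant of $F$ at the integers. The polygon $P(\Phi)$ is affinely equivalent to $\Gamma_{N,\tau}$.

Every closed convex semialgebraic subset of $\R^2$ has a second-order cone lift~\cite{Sch}. Apply this to the epigraph of $f(y)-\frac m2y^2$ over $[0,1]$. After an affine change of coordinates and two further inequalities, we obtain an $(r_0,p_0)$-lift of $H:=\epi(F-\frac m2x^2)$, where $r_0$ and $p_0$ do not depend on $N$ or $\tau$.

Fix an integer $q\ge2M/m$, and let $k:=\lceil\log N\rceil$. For each residue $a\in\{0,\dots,q-1\}$, put
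\[
\Pi^{(a)}:=\conv\big\{(x,x^2)\mid x=a+q(j-1),\ j=0,\dots,2^k\big\}.
\]
This is an affine image of $\Pi_k$. Over $[0,N-1]$, its lower boundary is the graph of $x^2+d(q-d)$, where $d\le q/2$ is the distance from $x$ to $a+q\Z$. Hence the lower boundary of
\[
C_a:=\big\{(x,\ y+\tfrac m2y')\mid(x,y)\in H,\ (x,y')\in\Pi^{(a)}\big\}
\]
is the graph of $F+\frac m2d(q-d)$. In particular, $C_a$ contains the vertices of $P(\Phi)$ whose abscissas lie in $a+q\Z$.

Let $u\le d$ be the distance from $x$ to $\Z$. The error bound for linear interpolation gives
\[
\Phi(x)-F(x)\le\tfrac M2u(1-u)\le\tfrac M2d\le\tfrac{mq}4d\le\tfrac m2d(q-d).
\]
Thus $C_a\subseteq\epi\Phi$, and Lemma~\ref{lem:union} proves (i).

(ii) By Yannakakis' theorem~\cite{Yan}, the extension complexity of a polygon equals the nonnegative rank of its slack matrix. The slack of the $j$th vertex with respect to the edge over $[x_i,x_{i+1}]$ is
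\begin{equation}\label{eq:slack}
N^{-2}(j-i)(j-i-1)\cdot f[x_i,x_{i+1},x_j],
\end{equation}
where the last factor is a divided difference. The numbers $(j-i)(j-i-1)$ form a submatrix of the slack matrix of $\Pi_k$. Its nonnegative rank is therefore $O(\log N)$.

Write $f=f_1/f_2$, where $f_1,f_2$ are polynomials and $f_2>0$ on $[0,1]$. Then
\[
W(y_1,y_2,y_3):=f_2(y_1)f_2(y_2)f_2(y_3)\,f[y_1,y_2,y_3]
\]
is a polynomial, and it is positive on $[0,1]^3$ because $f''>0$. By Handelman's theorem~\cite{Han}, a polynomial that is positive on this cube is a nonnegative combination of products of the functions $y_l$ and $1-y_l$. Hence the matrix $(f[x_i,x_{i+1},x_j])_{i,j}$ has nonnegative rank $O(1)$. Nonnegative rank is submultiplicative under entrywise products, so~\eqref{eq:slack} has nonnegative rank $O(\log N)$. The remaining edge of the polygon increases it by at most one.

(iii) Let $G\in\R[X,Y]$ be irreducible with $G(x,f(x))=0$. Since $f$ is not rational, $\deg_YG\ge2$. The polynomial $G$ is also irreducible over $\mathbb C$, since otherwise the graph of $f$ would lie in the finite intersection of two distinct conjugate curves. Let $\mathbb F\subseteq\mathbb C$ be the algebraic closure of the field generated by the coefficients of $G$. This field is countable, and we assume that $\tau\notin\mathbb F$.

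The projection to the $X$-line of the normalization of the curve $G=0$ has degree at least $2$. In characteristic zero, the affine line has no nontrivial connected unramified cover. So the finite set $B\subseteq\mathbb F$ of finite branch points is nonempty. Choose $b\in B$ with the smallest real part.

Put $\eta_j:=f(x_j)$, and regard $\mathbb F(\tau)$ as a rational function field. The finite points over which $\mathbb F(\tau,\eta_j)$ ramifies are exactly the points $Nb'-j$ with $b'\in B$. For $i<j$, every point $Nb'-i$ has larger real part than $Nb-j$. Hence the compositum $\mathbb F(\tau,\eta_0,\dots,\eta_{j-1})$ is unramified over $Nb-j$, and so it does not contain $\eta_j$.

Replace the abscissa $x$ by $Nx-\tau$, so that the vertices become $(j,\eta_j)$. Proposition~\ref{prop:count} now applies with $\kappa=N$, $D=2$ and $\delta=1$. It gives $N\le s^2\log(1+2Ns)$ for $s=\xc(\Gamma_{N,\tau})+2$, which proves (iii). \qed
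\end{proof}

The use of ramification in (iii) is a function field version of an idea of Dvornicich and Zannier~\cite{DZ}.

\begin{remark}
For $f(x)=-\sqrt{1+x}$ and $\tau=0$, the polygon $\Gamma_{N,\tau}$ is affinely equivalent to
\[
\conv\big\{(j,-\sqrt j)\mid j\in\Z,\ N\le j<2N\big\}.
\]
By (i), this polygon has an $(O(\log N),O(1))$-lift. Applying Proposition~\ref{prop:count} to the primes in $[N,2N)$ shows that its extension complexity is $\Omega(\sqrt N/\log N)$. So the gap already occurs for the square root of an integer variable.
\end{remark}

\section{On the exact linearization of rational lifts}\label{sec:rational}
In~\eqref{eq:example}, the vertex with integer abscissa $j$ has a preimage whose conic block is $(j+2,\ j,\ 2\sqrt{j+1})$. We now show that blocks with short rational entries cannot produce a superpolynomial gap. The construction in~\cite{BTN} folds the cone along a dihedral group. We fold it along $\mathrm{GL}_2(\Z)$ instead, so that the folds carry out the Euclidean algorithm.

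\begin{lemma}\label{lem:euclid}
For every integer $L\ge1$, there is a polyhedral cone $C_L\subseteq\Sp$ with a $(2(L+1)(L+2)+2,\ 0)$-lift that contains $(v_1^2,v_1v_2,v_2^2)$ for all $v\in\Z^2$ with $\|v\|_\infty\le2^L$.
\end{lemma}
\begin{proof}
On triples $(a,b,c)$, consider the reflections given by
\begin{align*}
\omega_0&=-2b,& e_0&=(0,-1,0),\\
\omega_m&=2b-ma,& e_m&=(0,1,m),\qquad m\ge1,
\end{align*}
and the swap $(a,b,c)\mapsto(c,b,a)$. On $(v_1^2,v_1v_2,v_2^2)$, these maps act by replacing $v$ with $(v_1,-v_2)$, with $(v_1,mv_1-v_2)$, and with $(v_2,v_1)$, respectively. Since such triples generate $\Sp$ as $v$ ranges over $\R^2$, all of these maps preserve $\Sp$.

A \emph{round} consists of the fold for $\omega_0$, then the folds for $\omega_m$ with $m=2^L,2^{L-1},\dots,1$, and finally the swap. Apply a round to the triple of an integer vector $v$ with $\|v\|_\infty\le2^L$.

If $v_1v_2=0$, then no fold changes the triple, and $b$ remains zero. Otherwise, after the first fold we may take $v_1,v_2>0$, and then $v_2\le2^Lv_1$. If $0\le v_2\le mv_1$ holds before the fold for $\omega_m$, then $0\le v_2\le mv_1/2$ holds after it. Just before the swap we thus have $0\le v_2\le v_1/2$. So the round at least halves $|v_1|$, and it does not increase $\|v\|_\infty$. After $L+1$ rounds, the triple lies in
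\[
C^0:=\{(a,0,c)\mid a,c\ge0\}\subseteq\Sp .
\]

Now start from $C^0$ and go through the $L+1$ rounds backwards. Apply the swap for each swap, and the operation $U$ of Lemma~\ref{lem:fold} for each fold. By that lemma, the resulting cone $C_L$ lies in $\Sp$ and contains all the required triples. There are $(L+1)(L+2)$ folds, and each adds two inequalities to the two that define $C^0$. \qed
\end{proof}

\begin{theorem}\label{thm:rational}
Let $P=\pi(\{x\in\mathcal L\mid Ax=b\})$ be a polytope of any dimension, where $\mathcal L\subseteq\R^{\bar n}$ is a product of second-order cones and $A,b,\pi$ are real. Let $L\ge1$ be an integer. Suppose that every vertex of $P$ has a feasible preimage $x$ such that, in each nonzero block $x^i$, all ratios $x^i_l/x^i_1$ are rational with denominator at most $2^L$. Then
\[
\xc(P)=O(\bar nL^2).
\]
\end{theorem}
\begin{proof}
Describe each factor of $\mathcal L$ by~\eqref{eq:split}, and replace every copy of $\Sp$ by $C_L$. This gives a linear system with $O(\bar nL^2)$ inequalities. Since $C_L\subseteq\Sp$, its image lies in $P$.

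Conversely, let $x^i$ be a block of the given preimage of a vertex. If $x^i=0$, take all $t_l=0$. Otherwise put $t_l:=(x^i_l)^2/x^i_1$, so that $\sum_lt_l\le x^i_1$. Write $x^i_l/x^i_1=v_2/v_1$ with integers $|v_2|\le v_1\le2^L$. Then
\[
(x^i_1,x^i_l,t_l)=\frac{x^i_1}{v_1^2}\,(v_1^2,v_1v_2,v_2^2)\in C_L .
\]
So the image of the linear system contains every vertex of $P$, and therefore it equals $P$. \qed
\end{proof}

For example, Theorem~\ref{thm:rational} applies to any SOCO formulation of a $0/1$ polytope in which the vertices are lifted by polynomials of bounded degree with rational coefficients of polynomial bit length. Every such formulation of polynomial size can be replaced by an exact LO formulation of polynomial size.

\section{Concluding remarks and future research}\label{sec:conclusion}
Curvature of the optimal value function is not the only difference between parametric SOCO and parametric LO. One three-dimensional cone can shorten the description of a piecewise linear value function exponentially, and additional cones give further exponential savings. The same gap appears whenever a strongly convex, nonrational algebraic function is interpolated on a generic uniform mesh. It disappears when the vertices have rational preimages of polynomial bit length.

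\paragraph{On the role of exactness}
Our lower bounds concern exact descriptions. By~\cite{BTN}, the polygon $P_N$ can be approximated within $\varepsilon$ by a linear lift of size $O(\log(N/\varepsilon))$. The bounds are nevertheless not a matter of number representation, because the competing LO problem may use any real coefficients at no cost.

\paragraph{Extension}
Lemma~\ref{lem:sample} turns a convex function into a polygon at logarithmic cost, over any family of cones. It thereby converts an arithmetic property of the function's values into a lower bound for lifts of a polytope. Theorem~\ref{thm:cones} uses algebraic degree in this way, and Remark~\ref{rem:exp} uses transcendence degree.

\paragraph{Future research}
We have not decided whether a superpolynomial gap between second-order cone lifts and linear lifts exists for $0/1$ polytopes. By Theorem~\ref{thm:rational}, some vertex in such an example would have no rational preimage of polynomial bit length. It also remains open whether the constant factor in Theorem~\ref{thm:cones} can be removed, so that $p+1$ cones are exponentially more powerful than $p$ cones for every $p$. Theorem~\ref{thm:gap} is the case $p=0$.

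\end{document}
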